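# Stable minimal surfaces and positive isotropic curvature: a sharp spectral inequality

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a covering stable minimal surface in a manifold of dimension $n\ge4$ with isotropic curvature at least $\sigma\ge 0$ satisfies the sharp inequality $-\Delta\ge\sigma/2$. In particular, a manifold with positive isotropic curvature contains no stable minimal surface conformal to $\mathbb C$. In dimension four, under an additional Ricci condition, we remove the conformal hypothesis and prove an inradius estimate. We also show that complete simply connected stable minimal surfaces in $\mathbb R^4$ are holomorphic. In contrast, the round sphere $S^{15}$ contains complete stable immersed minimal planes.

## 1. Introduction

Let $(M^n,g)$ be a Riemannian manifold with $n\ge4$. Let $\sigma(x)$ be the minimum of
$$R_{1313}+R_{1414}+R_{2323}+R_{2424}-2R_{1234}$$
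over orthonormal four-frames at $x$. Thus $\sigma=4$ on the unit sphere, and $M$ has *positive isotropic curvature* (PIC) if $\sigma>0$.

Throughout, $\Sigma$ is a connected Riemann surface and $f:\Sigma\to M$ is a nonconstant conformal branched minimal immersion, with induced area element $d\mu$. We call $f$ *stable* if the second variation of area is nonnegative on compactly supported normal fields. We call it *covering stable* if its lift to every finite cover is stable. For simply connected $\Sigma$ the two notions agree.

The surface $\Sigma$ is *parabolic* if there are $\phi_j\in C_c^\infty(\Sigma)$, eventually equal to $1$ on each compact set, with $\int|\nabla\phi_j|^2\to0$. Examples are $\mathbb C$, closed surfaces and finitely punctured closed surfaces.

### Known results

Micallef and Moore [MM] proved that minimal two-spheres in PIC manifolds are unstable. Fraser [F] and Fraser–Schoen [FS] treated large covers of tori. C. Li and Y. Wang [LW, Theorem 1.2] recently proved that no *closed* minimal surface in a PIC manifold is covering stable.

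For noncompact surfaces, M. Li [L] excluded stable minimal immersions of $\mathbb C$ under three assumptions:

- $M$ is complete, orientable and four-dimensional;
- $\inf\sigma>0$;
- $f^*g\ge c|dz|^2$ for some $c>0$.

In higher dimensions he needed uniformly positive complex sectional curvature.

Gromov and Schoen conjectured that stable minimal disks have inradius at most $C(n)\kappa^{-1/2}$ when $\sigma\ge\kappa>0$. Chow and Wang [CW] disproved this for every $n\geq4$, using a family of nonround metrics on $S^n$.

In Euclidean space, Micallef [M] proved that complete oriented parabolic stable minimal surfaces in $\mathbb R^4$ are holomorphic. The extensions to $\mathbb R^n$ for $\Sigma=\mathbb C$ in [ST], and for covering stable surfaces in [LW, Theorem 1.1], also concern parabolic surfaces.

### New results

**Theorem A.** *Let $n\ge4$, let $f:\Sigma\to M^n$ be covering stable, and suppose $\sigma\ge0$ on $f(\Sigma)$. Then*
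$$\frac12\int_\Sigma(\sigma\circ f)\,\phi^2\,d\mu\le\int_\Sigma|\nabla\phi|^2\,d\mu\qquad\text{for all }\phi\in C_c^\infty(\Sigma).\tag{1}$$

Neither $M$ nor $\Sigma$ need be complete, $M$ need not be orientable, and $\Sigma$ may have any topology.

**Corollary B.** *Under the same assumptions:*

1. *If $\sigma>0$ at one point of $f(\Sigma)$, then $\Sigma$ is not parabolic. In particular, every conformal branched minimal immersion of $\mathbb C$ into a PIC manifold is unstable.*
2. *If $\sigma\ge\kappa>0$, every relatively compact domain in $\Sigma$ has first Dirichlet eigenvalue at least $\kappa/2$. If $\Sigma$ is also complete, its intrinsic balls satisfy*
$$\limsup_{r\to\infty}r^{-1}\log\operatorname{Area}(B_r)\ge\sqrt{2\kappa}.$$

Part 1 removes all three of M. Li's assumptions. It also contains his higher-dimensional theorem and [LW, Theorem 1.2]. Part 2 gives a sharp substitute for the false inradius conjecture.

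In dimension four, a Ricci condition lets us dispense with the conformal hypothesis. Let $\varrho$ be the sum of the two smallest eigenvalues of the Ricci tensor of $M$.

**Theorem C.** *Let $n=4$, and consider unbranched minimal immersions.*

1. *If $\sigma\ge\kappa$ and $\varrho\ge\kappa$ for a constant $\kappa>0$, then every compact stable minimal disk $D$ satisfies $\sup_{p\in D} d_D(p,\partial D)\le 11/\sqrt\kappa$.*
2. *Suppose $\sigma\ge0$ and $\varrho\ge0$. If $\Sigma$ is complete and its universal cover is stable, then $\sigma\circ f\equiv0$. In particular, no such surface exists if $M$ is PIC and $\varrho\geq0$.*
3. *A complete oriented minimal surface in $\mathbb R^4$ with stable universal cover is holomorphic for a constant orthogonal complex structure.*

Parts 1 and 2 fail in high dimensions, even in constant curvature.

**Theorem D.** *For every $n\ge15$, the round $S^n$ contains a closed embedded minimal surface whose universal cover is a complete stable immersed plane.*

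Thus, for immersed disks, the inradius conjecture fails already for the round metric.

### Sharpness

The constant in (1) is optimal in every dimension. An open hemisphere of a totally geodesic $S^2\subset S^n$ is stable and has first eigenvalue $2=\sigma/2$.

Covering stability cannot be weakened to stability, because PIC manifolds can contain closed stable minimal surfaces [FS, LW].

Nonparabolic complete stable planes occur in complete uniformly PIC manifolds of every dimension $n\ge4$. Letting $L\to\infty$ in the metrics of [CW, §3.2] gives the complete metric
$$\frac{g_{\mathbb H^2}+g_{S^{n-2}}}{6(1+r^2)}$$
on $\mathbb H^2\times S^{n-2}$, where $r$ is the distance from a point of $\mathbb H^2$. As a smooth local limit of their metrics, it has $\sigma\ge4$. The planes $\mathbb H^2\times\{p\}$ are stable, since projection onto them is $1$-Lipschitz.

### Method

Isotropic curvature controls the second variation only on isotropic sections of the complexified normal bundle. If $G$ is a holomorphic frame, orthonormal for the complex bilinear form, then cutting it off by $\phi$ costs $\int|\nabla\phi|^2|G|^2$, and $|G|$ is uncontrolled. We instead solve a nonlinear Cauchy–Riemann equation for $G$, chosen so that the large directions of $G$ cancel in $\bar\partial(\phi G)$.

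The idea of twisting by flat bundles and approximating them by finite covers comes from [LW], where it rests on [LS].

## 2. Second variation and covers

In §§2–3, fix a smooth conformal metric on $\Sigma$, with area element $d\mu_0$. The normal bundle $N$ has rank $k=n-2\ge2$ and extends smoothly across branch points.

On $E=N\otimes\mathbb C$, write $(\cdot,\cdot)$ for the complex bilinear form, $\mathsf T$ for the associated transpose, and $*$ for the Hermitian adjoint. Put $\bar\partial=(\nabla^\perp)^{0,1}$. We normalize the norm on $(0,1)$-forms so that $|\bar\partial\phi|=|\nabla\phi|$ for real $\phi$. Matrix norms are Hilbert–Schmidt unless stated otherwise.

The complexified second variation formula ([M, F]; see [LW, §2]) is
$$Q(s)=4\int\Big(|\nabla^\perp_{\bar z}s|^2-|(\nabla_zs)^{\rm tan}|^2-R(f_z,s,f_{\bar z},\bar s)\Big)dx\,dy.$$
It equals the sum of the second variations in the directions $\operatorname{Re}s$ and $\operatorname{Im}s$. We write it as
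$$Q(s)=\int\big(|\bar\partial s|^2-W(s)\big)\,d\mu_0,$$
where $W$ is a smooth Hermitian form on $E$.

Let $v\in E$ satisfy $(v,v)=0$. If $f^*g=\lambda^2|dz|^2$, then $f_z=\frac\lambda2(e_1-ie_2)$ and $v=\frac{|v|}{\sqrt2}(e_3-ie_4)$ for some orthonormal four-frame. Hence
$$W(v)\,d\mu_0\ge\tfrac12(\sigma\circ f)|v|^2\,d\mu\qquad\text{whenever }(v,v)=0.\tag{2}$$

**Lemma 2.1.** *If $f$ is covering stable, then its lift to every cover is stable.*

*Proof.* We use Scott's theorem [Sc]: if a connected cover of a surface has finitely generated fundamental group, then each compact subset of it embeds in an intermediate finite cover.

A test section on an arbitrary connected cover is supported in a compact connected subsurface $C$. This subsurface lifts homeomorphically to the cover associated with the image of $\pi_1C$, which is finitely generated. So $C$ embeds in a finite cover of $\Sigma$, where $Q\ge0$. ∎

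Let $\Omega\subset\Sigma$ be a compact connected subsurface with nonempty smooth boundary. Let $\widetilde\Omega$ be its universal cover. The group $\Gamma=\pi_1\Omega$ is free of finite rank.

A *twisted section* is a section $S$ of $\operatorname{Hom}(\mathbb C^k,E)$ over $\widetilde\Omega$, locally of class $W^{1,4}$ up to the boundary, such that
$$S(\gamma x)=S(x)\rho(\gamma)^{-1}\qquad(\gamma\in\Gamma)$$
for some homomorphism $\rho:\Gamma\to O(k)$. If $s_1,\dots,s_k$ are its columns, put $W(S)=\sum_aW(s_a)$. The quantities $|S|$, $|\bar\partial S|$, $W(S)$ and $SS^*$ descend to $\Omega$. Define
$$Q(S)=\int_\Omega\big(|\bar\partial S|^2-W(S)\big)\,d\mu_0.$$

**Lemma 2.2** (compare [LW, §3]). *Suppose $f$ is covering stable and $\pi_1\Omega\to\pi_1\Sigma$ is injective. Then $Q(S)\ge0$ for every twisted section $S$ that vanishes on the boundary.*

*Proof.* Each connected finite cover of $\Omega$ embeds in a cover of $\Sigma$, so it is stable by Lemma 2.1.

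Fix $\delta>0$. Partition the unit sphere of $\mathbb R^k$ into finitely many measurable sets $U_y$, $y\in Y$, of equal measure and of diameter at most $\delta$. Choose $v_y\in U_y$.

For each free generator $\gamma_j$ of $\Gamma$, the measures of the sets $\rho(\gamma_j)U_y\cap U_{y'}$ form a multiple of a doubly stochastic matrix. By Birkhoff's theorem, there is a permutation $y\mapsto\gamma_jy$ such that $\rho(\gamma_j)U_y$ meets $U_{\gamma_jy}$ for every $y$. These permutations define an action of $\Gamma$ on $Y$, and
$$|v_{\gamma y}-\rho(\gamma)v_y|\le2\delta|\gamma|,$$
where $|\gamma|$ is the word length.

Choose $\eta\in C_c^\infty(\widetilde\Omega)$, independent of $\delta$, with $\sum_\gamma\eta(\gamma x)=1$. Set
$$s(x,y)=S(x)\sum_{\gamma\in\Gamma}\eta(\gamma x)\rho(\gamma)^{-1}v_{\gamma y}.$$
This is invariant under the diagonal action of $\Gamma$. It therefore defines a section on the finite cover $(\widetilde\Omega\times Y)/\Gamma$, vanishing on the boundary.

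On a fixed relatively compact fundamental domain, the sum equals $v_y+O(\delta)$ in $C^1$, uniformly in $y$. The average of $v_yv_y^{\mathsf T}$ over $Y$ is $I/k+O(\delta)$. Hence
$$0\le Q(s)/|Y|=Q(S)/k+O(\delta).$$
Let $\delta\to0$. ∎

## 3. Proof of Theorem A

The following proposition is the main step. It does not use stability or any curvature bound.

**Proposition 3.1.** *For every real $\phi\in C_c^\infty(\operatorname{int}\Omega)$ there is a twisted section $S$, vanishing on the boundary, such that*
$$S^{\mathsf T}S=\phi^2I\qquad\text{and}\qquad|\bar\partial S|^2\le k|\nabla\phi|^2\quad\text{a.e.}$$

We need two lemmas.

**Lemma 3.2.** *Let $S_j$ be twisted sections that are real and uniformly bounded on the boundary. Suppose $|\bar\partial S_j|\le C(1+|S_j|)$ a.e. Then a subsequence converges, locally uniformly and weakly in $W^{1,4}_{\rm loc}$ up to the boundary, to a twisted section.*

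*Proof.* Since $O(k)$ is compact and $\Gamma$ is finitely generated, we may assume that the homomorphisms $\rho_j$ converge. Put $m_j=\max|S_j|$.

Suppose first that $m_j$ is bounded. In a local conformal coordinate and a real orthonormal frame of $N$, both $S_j$ and $\partial_{\bar z}S_j$ are uniformly bounded. Near a boundary point, use a half-disk coordinate and extend $S_j$ by $S_j(\bar z)=\overline{S_j(z)}$. This preserves the bounds, because the boundary values are real. The interior $L^4$ estimate for $\partial_{\bar z}$ gives local $W^{1,4}$ bounds. The compact embedding $W^{1,4}\subset C^0$ then gives the conclusion.

Suppose instead that $m_j\to\infty$ along a subsequence. The first case applies to $S_j/m_j$. It gives a limit $S$ with $\max|S|=1$, with zero boundary values, and with $|\bar\partial S|\le C|S|$.

Extend $S$ by zero across a boundary arc. Carleman's unique continuation theorem [MS, §2.3] states that a vector-valued $W^{1,4}$ solution of $|\partial_{\bar z}S|\le C'|S|$ on a connected domain vanishes identically if it vanishes on an open set. Hence $S\equiv0$, a contradiction. ∎

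**Lemma 3.3.** *Let $A$ be a continuous $\operatorname{End}E$-valued $(0,1)$-form on $\Omega$ with $A^{\mathsf T}=-A$. There is a twisted section $G$ such that*
$$\bar\partial G+AG=0,\qquad G^{\mathsf T}G=I,\qquad G\text{ is real on the boundary}.\tag{3}$$
*The endomorphism $P_A=GG^*$ depends only on $A$. In the uniform topologies, the map $A\mapsto P_A$ is continuous and takes bounded sets to precompact sets.*

*Proof. Existence for smooth $A$.* We use Donaldson's theorem [D, Theorem 1] in complex dimension one. It states that a holomorphic vector bundle over a compact Riemann surface with nonempty boundary has a unique flat Hermitian metric with prescribed smooth boundary values.

Apply this to $(E,\bar\partial+A)$, with the original metric as boundary value, and call the solution $H$.

Since $A$ is skew, the bilinear form defines a holomorphic isomorphism $E\to E^*$. The pullback of the dual metric of $H$ under this isomorphism is flat and has the same boundary values as $H$. By uniqueness it equals $H$. The isomorphism is therefore a holomorphic isometry, so the bilinear form is parallel for the Chern connection of $H$.

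Take a real orthonormal frame at one boundary point of $\widetilde\Omega$, and extend it by parallel transport for this flat connection. The resulting frame $G$ is holomorphic for $\bar\partial+A$, unitary for $H$, and satisfies $G^{\mathsf T}G=I$. Since $U(k)\cap O(k,\mathbb C)=O(k)$, its monodromy lies in $O(k)$ and it is real at every boundary point.

*Existence for continuous $A$.* Approximate $A$ uniformly by smooth skew forms and apply Lemma 3.2. The lemma applies because $|G|^2=k$ on the boundary.

*Uniqueness.* If $G$ and $G'$ solve (3), then $U=G^{\mathsf T}G'$ is holomorphic and $U^{\mathsf T}U=I$. The function
$$|U|^2=k+2|\operatorname{Im}U|^2$$
descends to $\Omega$, is subharmonic, and equals $k$ on the boundary. So $U$ is real, and hence is a constant in $O(k)$. Since $G'=GU$, we get $G'G'^*=GG^*$.

*Compactness and continuity.* Precompactness follows from Lemma 3.2. If $A_j\to A$ uniformly, every subsequential limit of the corresponding $G_j$ solves (3) for $A$. Uniqueness then gives $P_{A_j}\to P_A$. ∎

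*Proof of Proposition 3.1.* Fix $\varepsilon\in(0,1)$ and let $\psi=\sqrt{\phi^2+\varepsilon^2}$. Let $\mathcal C$ be the set of continuous sections $F$ of $\operatorname{End}E$ over $\Omega$ with $F^{\mathsf T}=-F$ and operator norm at most $1$. This set is closed, bounded and convex. For $F\in\mathcal C$ define
$$\Phi(F)=(P-I)(P+I)^{-1},\qquad\text{where }P=P_A\text{ and }A=\bar\partial\log\psi\otimes F.$$

The endomorphism $P$ is positive Hermitian, so $\Phi(F)$ has operator norm less than $1$. The identity $G^{\mathsf T}G=I$ gives $P^{\mathsf T}=P^{-1}$, so $\Phi(F)^{\mathsf T}=-\Phi(F)$. Thus $\Phi$ maps $\mathcal C$ to itself. By Lemma 3.3 it is continuous and has precompact image. Schauder's theorem gives a fixed point $F$.

Let $G$ be the corresponding solution of (3), and put $S_\varepsilon=\psi G$. Then
$$\bar\partial S_\varepsilon=\bar\partial\psi\otimes(I-F)G=2\,\bar\partial\psi\otimes(I+P)^{-1}G.$$
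Since $GG^*=P$, and $4t\le(1+t)^2$ for all real $t$,
$$|\bar\partial S_\varepsilon|^2=|\nabla\psi|^2\operatorname{tr}\big(4P(I+P)^{-2}\big)\le k|\nabla\psi|^2\le k|\nabla\phi|^2.$$

We also have $S_\varepsilon^{\mathsf T}S_\varepsilon=(\phi^2+\varepsilon^2)I$. On the boundary, $S_\varepsilon$ is real and $|S_\varepsilon|^2=k\varepsilon^2$. By Lemma 3.2, a subsequence converges as $\varepsilon\to0$. The pointwise bound on $\bar\partial S_\varepsilon$ is a convex condition, so it survives the weak limit. The limit has all the required properties. ∎

*Proof of Theorem A.* Suppose first that $\Sigma$ is noncompact. Choose $\Omega$ containing $\operatorname{supp}\phi$ in its interior. After adding any complementary disks to $\Omega$, the map $\pi_1\Omega\to\pi_1\Sigma$ is injective.

Let $S$ be given by Proposition 3.1. Its columns satisfy $(s_a,s_b)=\phi^2\delta_{ab}$. Hence $s_a\pm is_b$ is isotropic for $a\ne b$, and $|s_a|^2\ge\phi^2$. The parallelogram identity gives
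$$2(k-1)W(S)=\sum_{a<b}\big(W(s_a+is_b)+W(s_a-is_b)\big),$$
and the same identity holds with $|\cdot|^2$ in place of $W$. By (2) and $\sigma\ge0$,
$$W(S)\,d\mu_0\ge\tfrac12(\sigma\circ f)|S|^2\,d\mu\ge\tfrac k2(\sigma\circ f)\phi^2\,d\mu.$$
Lemma 2.2 and the conformal invariance of the Dirichlet integral now give
$$0\le Q(S)\le k\int|\nabla\phi|^2\,d\mu-\frac k2\int(\sigma\circ f)\phi^2\,d\mu.$$
This is (1).

Now suppose that $\Sigma$ is closed. Remove a point if it is a sphere, and otherwise pass to an infinite cyclic cover. The new surface is noncompact and parabolic. It is covering stable, by simple connectivity in the first case and by Lemma 2.1 in the second. Applying (1) to its cutoffs $\phi_j$ gives $\sigma\circ f\equiv0$. So (1) also holds on $\Sigma$. ∎

*Proof of Corollary B.* Part 1 follows by inserting the cutoffs $\phi_j$ into (1). The eigenvalue bound is immediate from (1).

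The growth bound follows by the standard argument of Brooks. Suppose the upper limit is less than $2a$. Then $e^{-ar}\in L^2$, where $r$ is the distance from the center. Insert $(e^{-ar}-e^{-aR})_+$ into (1) and let $R\to\infty$. This gives $\kappa/2\le a^2$. ∎

## 4. Dimension four

In this section $n=4$, $f$ is unbranched, and $\Sigma$ is simply connected. All norms, operators and integrals refer to the induced metric, whose Gauss curvature is $K$.

Choose local oriented orthonormal frames $e_1,e_2$ of $T\Sigma$ and $e_3,e_4$ of $N$. Put $\omega=\langle\nabla e_3,e_4\rangle$, and define functions $B$ and $V$ by
$$d\omega=B\,d\mu,\qquad V=\tfrac12\big(|\mathrm{II}|^2+R_{1313}+R_{1414}+R_{2323}+R_{2424}\big).$$

Write $a=\mathrm{II}(e_1,e_1)$ and $b=\mathrm{II}(e_1,e_2)$, so that $|\mathrm{II}|^2=2(|a|^2+|b|^2)$. The Gauss and Ricci equations give
$$K=R_{1212}-|a|^2-|b|^2,\qquad |B|\le|R_{1234}|+2|a\wedge b|.$$
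It follows that
$$V-|B|\ge\tfrac12\sigma+\big(|a|^2+|b|^2-2|a\wedge b|\big)\ge\tfrac12\sigma,\tag{4}$$
$$V+K=\tfrac12\big(\operatorname{Ric}(e_1,e_1)+\operatorname{Ric}(e_2,e_2)\big)\ge\tfrac12\varrho.\tag{5}$$

Let $\Omega$ be a compact stable disk, and let $X$ be a smooth vector field on it with $\operatorname{div}X=B$. Then $\iota_Xd\mu-\omega$ is exact. After rotating the normal frame we may therefore assume $\omega=\iota_Xd\mu$. Adding the second variations in the directions $ue_3$ and $ue_4$ gives
$$\int_\Omega\Big(|\nabla u|^2+(|X|^2-V)u^2\Big)\ge0\tag{6}$$
for every Lipschitz function $u$ vanishing on $\partial\Omega$.

**Proposition 4.1.** *Let $\Omega$ be a compact stable disk, $c\ge0$ a constant, and $\beta>0$ a smooth function on $\Omega$. Suppose that*
$$|B|\le V-c\qquad\text{and}\qquad-\Delta\log\beta\le V-c.$$
*Then every nonnegative $\chi\in C_c^\infty(\operatorname{int}\Omega)$ satisfies*
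$$\int\beta^2|\nabla\chi|^2\ge c\int\beta^2\chi^2.\tag{7}$$
*Suppose also that $q\in C_c^\infty(\operatorname{int}\Omega)$ is not identically zero, that $0\le q\le V-c-|B|$, and that $\chi=1$ on $\operatorname{supp}q$. Then*
$$\int\beta^2|\nabla\chi|^2\ge\frac{\big(\int q^2\big)^2}{\int\beta^{-2}|\nabla q|^2}.\tag{8}$$

*Proof.* Put $V_0=V-c$ and $\tau=V_0+\Delta\log\beta\ge0$. We choose $u$ and $X$ in (6).

*Step 1: the function $u$.* Fix $\varepsilon>0$ and let $Z=\nabla\log(\chi+\varepsilon)$. Consider the problem
$$-\Delta w-\operatorname{div}\big((1-e^{-w_+})Z\big)=\tau,\qquad w\in H^1_0(\Omega).$$
The nonlinear factor takes values in $[0,1]$. Schauder's theorem in $L^2$ therefore gives a solution with $\|\nabla w\|_2\le\|Z\|_2+C$, where $C$ is independent of $\varepsilon$.

Testing with $w_-=\max(-w,0)$ gives $-\int|\nabla w_-|^2=\int\tau w_-\ge0$, so $w\ge0$. Elliptic regularity then shows that $w$ is smooth up to the boundary.

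Define
$$v=\beta(\chi+\varepsilon)e^w,\qquad Y=-\nabla\log\beta-\nabla w-(1-e^{-w})Z.$$
Direct computation gives
$$\operatorname{div}Y=V_0,\qquad\nabla v+vY=\beta\nabla\chi.$$

Let $\delta=\varepsilon\max\beta$ and $u=(v-\delta)_+$. Then $u$ vanishes on $\partial\Omega$, and
$$u\ge(\beta\chi-\delta)_+,\qquad|\nabla u+uY|\le\beta|\nabla\chi|+\delta|Y|.\tag{9}$$
Since $\nabla\chi=0$ wherever $\chi=0$, dominated convergence gives $\varepsilon\|Z\|_2\to0$. Hence
$$\delta\|Y\|_2\to0\qquad\text{as }\varepsilon\to0.\tag{10}$$

*Step 2: the field $X$.* Fix $\eta>0$, and choose a smooth $\xi>0$ with $u^2\le\xi\le u^2+\eta$. Let $\mathcal G$ be the Dirichlet Green operator of $-\operatorname{div}(\xi^{-1}\nabla\,\cdot\,)$ on $\Omega$. Define the symmetric form
$$\mathcal E(h_1,h_2)=\int h_1\,\mathcal Gh_2=\int\xi^{-1}\langle\nabla\mathcal Gh_1,\nabla\mathcal Gh_2\rangle.$$
By the maximum principle, $\mathcal E(h_1,h_2)\ge0$ whenever $h_1,h_2\ge0$.

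Take $X=-\xi^{-1}\nabla\mathcal GB$. Then $\operatorname{div}X=B$ and $\int\xi|X|^2=\mathcal E(B,B)$. Also $\mathcal E(V_0,V_0)=-\int\langle Y,\nabla\mathcal GV_0\rangle$, so Cauchy–Schwarz gives $\mathcal E(V_0,V_0)\le\int\xi|Y|^2$.

Integrating by parts and using (6), we obtain
$$\begin{aligned}
\int|\nabla u+uY|^2-c\int u^2&=\int\Big(|\nabla u|^2+(|Y|^2-V)u^2\Big)\\
&\ge\int(|Y|^2-|X|^2)u^2\\
&\ge\mathcal E(V_0,V_0)-\mathcal E(B,B)-\eta\|Y\|_2^2\\
&=\mathcal E(V_0+B,V_0-B)-\eta\|Y\|_2^2.
\end{aligned}$$
Since $V_0\pm B\ge0$, the first term in the last line is nonnegative. Let $\eta\to0$ and then $\varepsilon\to0$. By (9) and (10), this proves (7).

For (8), we have $V_0\pm B\ge q$, so
$$\mathcal E(V_0+B,V_0-B)\ge\mathcal E(q,q)\ge\frac{(\int q^2)^2}{\int\xi^{-1}|\nabla q|^2}.$$
The second inequality is Cauchy–Schwarz applied to $\int q^2=\int\xi^{-1}\langle\nabla q,\nabla\mathcal Gq\rangle$. For small $\varepsilon$ we have $\xi\ge(\beta-\delta)^2$ on $\operatorname{supp}q$. Taking the same limits proves (8). ∎

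### Proof of Theorem C, parts 2 and 3

Pass to the universal cover. By (4) and (5), $V\ge|B|$ and $V\ge-K$. We claim that $V\equiv|B|$.

Suppose not. Choose a nonzero smooth $q$, supported in a small disk, with $0\le q\le V-|B|$. We apply (8) with $c=0$ on an exhaustion by disks. Its right side is a positive number independent of $\chi$.

If $\Sigma$ is conformal to $\mathbb C$, take $\beta=1$. Parabolicity makes the left side of (8) arbitrarily small, which is a contradiction. If $\Sigma$ is a sphere, remove a point outside $\operatorname{supp}q$ and argue in the same way.

Otherwise $\Sigma$ is the unit disk with a complete metric $\lambda^2|dz|^2$. Take $\beta=1/\lambda$, the weight used in codimension one in [dCP, FCS]. Then $-\Delta\log\beta=-K\le V$, and $\beta^2d\mu=dx\,dy$. The left side of (8) is thus at most $\pi\sup|\nabla\chi|^2$. Completeness makes this arbitrarily small, which proves the claim.

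By (4), we conclude that $\sigma\circ f\equiv0$, $|a|=|b|$ and $a\perp b$. This proves part 2.

In $\mathbb R^4$, the last two conditions say that $(f_{zz},f_{zz})=0$. If $f_z\wedge f_{zz}\equiv0$, the surface is a plane. Otherwise, on some disk, $f_z$ and $f_{zz}$ span a maximal isotropic subspace $\Pi\subset\mathbb C^4$. Differentiating the isotropy relations shows that $f_{zzz}$ is orthogonal to $\Pi$ for the bilinear form, so $f_{zzz}\in\Pi$.

Since $f_z$ is holomorphic, $\Pi$ is constant, and $f_z\in\Pi$ on all of $\Sigma$. Thus $f$ is holomorphic for the orthogonal complex structure whose $i$-eigenspace is $\Pi$. ∎

### Proof of Theorem C, part 1

Rescale so that $\kappa=2$. By (4) and (5), $V-1\ge|B|$ and $V-1\ge K_-:=\max(-K,0)$. So (7) holds with $c=1$ whenever $-\Delta\log\beta\le K_-$. By approximation, it holds for nonnegative Lipschitz $\chi$ vanishing on $\partial D$.

Identify $D$ conformally with the unit disk, with $p=0$ and metric $\lambda^2|dz|^2$. Write $z=e^{-t+i\theta}$ and $r=d_D(p,\cdot)$. Put
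$$D_t=\{|z|<e^{-t}\},\qquad\mathcal A(t)=\operatorname{Area}(D_t),\qquad\nu(t)=\frac1{2\pi}\int_{D_t}K_+.$$
By continuity there is $T\ge1$ with $\nu(T)=1-1/T$.

*Step 1: distances.* Apply (7) with $\beta=1$ and $\chi=\min(1,-t^{-1}\log|z|)$, for fixed $t>0$. This gives $\mathcal A(t)\le2\pi/t$.

Huber's isoperimetric inequality [H] states that the length $\ell(t)$ of $\partial D_t$ satisfies $\ell^2\ge4\pi(1-\nu)\mathcal A$. Cauchy–Schwarz gives $\ell^2\le-2\pi\mathcal A'$. Hence $-\mathcal A'\ge2\mathcal A/T$ for $t\ge T$, and
$$\mathcal A(jT)\le\frac{2\pi}Te^{-2(j-1)}\qquad(j\ge1).$$

By Cauchy–Schwarz, the radial segments $t_1\le t\le t_2$ have average length at most $\sqrt{(t_2-t_1)\mathcal A(t_1)/2\pi}$. Sum this over the intervals $[T/2,T]$ and $[jT,(j+1)T]$ for $j\geq1$. For every $t\ge T/2$ we get
$$\frac1{2\pi}\int_0^{2\pi}r(t,\theta)\,d\theta\le1+\frac1{1-e^{-1}}<2.6.\tag{11}$$

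*Step 2: a weight.* Let
$$U(z)=\frac1{2\pi}\int_{D_T}\log|z-\zeta|\,K_+(\zeta)\,d\mu(\zeta),\qquad\beta=\frac{e^{-U}}\lambda,$$
and put $dm=\beta^2d\mu=e^{-2U}dx\,dy$. Then
$$-\Delta\log\beta=K_+\mathbf 1_{D_T}-K\le K_-.$$
Although $\beta$ need not be smooth, (7) still holds for it. Indeed, $K_+\mathbf 1_{D_T}$ is an increasing limit of smooth nonnegative functions, and their potentials converge uniformly to $U$.

The measure defining $U$ has mass $1-1/T$. Jensen's inequality, used as in [BM], gives
$$m(D)\le\sup_\zeta\int_{|z|<1}|z-\zeta|^{-2+2/T}dx\,dy\le\pi T.$$

For $0\le t\le T$ we have $U\le(1-1/T)\log(2|z|)$, and hence $dm\ge(4e^2)^{-1}dt\,d\theta$. Integrate over $T/2\le t\le T$, using (11) and Jensen's inequality. This gives
$$\mathcal I:=\int_De^{-r}\,dm\ge\frac{\pi T}4e^{-4.6}.$$

*Step 3: conclusion.* Let $R<d_D(p,\partial D)$ and $\chi=(e^{-r/2}-e^{-R/2})_+$. Then $|\nabla\chi|^2\le e^{-r}/4$ and $e^{-r}\le2\chi^2+2e^{-R}$. By (7),
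$$\mathcal I\le2\int|\nabla\chi|^2dm+2e^{-R}m(D)\le\tfrac12\mathcal I+2\pi Te^{-R}.$$
Comparing the two bounds on $\mathcal I$ gives $R\le4.6+\log16<7.4$. Undoing the scaling, $d_D(p,\partial D)\le7.4\sqrt{2/\kappa}<11/\sqrt\kappa$. ∎

## 5. Proof of Theorem D

We find a symmetric holomorphic curve in a flat $8$-torus whose universal cover is strictly stable. We then transplant it to a neighborhood of the Clifford torus in $S^{15}$.

**Step 1: the curve.** Let $C$ be the genus four hyperelliptic curve $w^2=\xi^9-\xi$. With $\zeta=e^{2\pi i/16}$, it has the automorphism
$$\gamma(\xi,w)=(\zeta^2\xi,\zeta w),$$
and $\gamma^8$ is the hyperelliptic involution. The quotient map $C\to C/\langle\gamma\rangle=\mathbb P^1$ is $\xi^8$, which is branched only over $0,1,\infty$. The Abel–Jacobi map based at the fixed point $\infty$ embeds $C$ equivariantly in its Jacobian $J$.

On $H_1(C,\mathbb Z)\cong\mathbb Z^8$ we have $\gamma^8=-1$. So $H_1(C,\mathbb Z)$ is a torsion-free module of rank one over the principal ideal domain $\mathbb Z[\zeta]$, and is therefore free. We may thus identify $J=\mathbb R^8/2\pi\mathbb Z^8$ in such a way that
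$$\gamma(\theta_1,\dots,\theta_8)=(-\theta_8,\theta_1,\dots,\theta_7).$$

The complex structure of $J$ commutes with this orthogonal map, which has eight distinct eigenvalues. It therefore acts by $\pm i$ on each of the mutually orthogonal complex eigenlines, and so is itself orthogonal. Thus the standard flat metric on $J$ is Kähler, and $C$ is minimal.

Let $H=\{t\in\mathbb R^8:\sum t_j=0\}$, and let $\gamma$ act on $H$ by $t\mapsto(t_8,t_1,\dots,t_7)$. The normal bundle of $C\times\{0\}$ in the flat manifold $J\times H$ is $\mathcal N\oplus H$, where $\mathcal N$ is the holomorphic normal bundle:
$$0\to TC\to\mathcal O^4\to\mathcal N\to0.\tag{12}$$
By the second variation formula for complex submanifolds [Si], the index form is
$$Q_0(s,v)=c_0\int|\bar\partial s|^2+\int|\nabla v|^2,\tag{13}$$
where $c_0>0$ is a normalizing constant.

**Step 2: there are no invariant Jacobi fields.** By (13), the space of Jacobi fields on $C$ is $H^0(\mathcal N)\oplus H$. Neither $H$ nor $H^0(\mathcal O^4)$ contains a nonzero $\gamma$-invariant vector.

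An invariant holomorphic quadratic differential on $C$ descends to $\mathbb P^1$ with at most three simple poles, so it vanishes. By Serre duality, $H^1(TC)$ has no nonzero invariant vector. The cohomology sequence of (12) now shows that $H^0(\mathcal N)$ has none either.

**Step 3: the universal cover is strictly stable.** We claim that there is $c_1>0$ such that
$$Q_0(s,v)\ge c_1\|(s,v)\|_{H^1}^2\tag{14}$$
for all compactly supported normal fields on the universal cover of $C$. The zeroth-order terms in the usual real index form are bounded, so it suffices to prove (14) with the $L^2$ norm on the right. For that estimate we may use any metrics on $C$ and $\mathcal N$ in (13), since $C$ is compact.

The forms $\xi^jd\xi/w$, $0\le j\le3$, are a basis of the holomorphic differentials on $C$. Hence (12) is the pullback under $\xi:C\to\mathbb P^1$ of the sequence
$$0\to\mathcal O(-3)\to\mathcal O^4\to\mathcal O(1)^3\to0,$$
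whose first map is $(1,\xi,\xi^2,\xi^3)$. Thus $\mathcal N\cong L^{\oplus3}$, where $\deg L=2=\frac13\deg K_C$.

Give $C$ its hyperbolic metric, and give $L$ a metric of constant curvature. On the upper half-plane $\{x+iy:y>0\}$, the pullback of $L$ has a holomorphic frame of squared norm $y^{2/3}$. So it suffices to prove
$$\int|(\partial_x+i\partial_y)F|^2y^{2\alpha}\,dx\,dy\ge\big(\tfrac12-\alpha\big)^2\int|F|^2y^{2\alpha-2}\,dx\,dy\tag{15}$$
for compactly supported $F$. We need $\alpha=1/3$ for $\mathcal N$ and $\alpha=0$ for $H$.

Let $G$ be the Fourier transform of $y^\alpha F$ in $x$, with frequency $\omega$. At each frequency, the left side of (15) becomes $\int|G'+pG|^2dy$, where $p=\omega-\alpha/y$. For any real function $p$,
$$\int|G'+pG|^2dy=\int\big(|G'|^2+(p^2-p')|G|^2\big)dy.$$
This expression is nonnegative when $p$ is replaced by $\tilde p=2\alpha\omega-1/(2y)$. Moreover,
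$$(p^2-p')-(\tilde p^2-\tilde p')=(1-4\alpha^2)\omega^2+\big(\tfrac12-\alpha\big)^2y^{-2}.$$
This proves (15) for $0\le\alpha\le1/2$, and hence (14).

**Step 4: perturbation.** On $J\times\{t\in H:|t|<1\}$, consider the $\gamma$-invariant metrics
$$g_\varepsilon=\sum_{j=1}^8\Big((1+\varepsilon t_j)\,d\theta_j^2+\frac{dt_j^2}{1+\varepsilon t_j}\Big),\qquad|\varepsilon|<1.$$
They depend smoothly on $\varepsilon$, and $g_0$ is the flat metric.

Consider the Euler–Lagrange operator of $g_\varepsilon$-area on normal graphs over $C$. It is a smooth equivariant map from small $C^{2,1/2}$ sections of $\mathcal N\oplus H$ to $C^{0,1/2}$ sections. At $\varepsilon=0$, its linearization at the zero section is the Jacobi operator. This operator is elliptic and self-adjoint, so by Step 2 it is invertible on invariant sections.

For small $\varepsilon$, the implicit function theorem and elliptic regularity give embedded $g_\varepsilon$-minimal surfaces $C_\varepsilon$, which converge smoothly to $C$ as $\varepsilon\to0$.

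Identify their normal bundles with that of $C$ by projection. The coefficients of the index forms $Q_\varepsilon$ converge uniformly on $C$, and hence on its universal cover. There we have $|Q_\varepsilon-Q_0|\le o(1)\|\cdot\|_{H^1}^2$. By (14), the universal cover of $C_\varepsilon$ is stable for small $\varepsilon$.

**Step 5: passing to the sphere.** Take $\varepsilon=2/m$ with $m$ a large integer. The formula
$$z_j=m\sqrt{1+\varepsilon t_j}\;e^{i\theta_j/m},\qquad\theta\in\mathbb R^8/2\pi m\mathbb Z^8,$$
embeds a finite cover of $(J\times\{|t|<1\},g_\varepsilon)$ isometrically as an open subset of the sphere of radius $\sqrt8\,m$ in $\mathbb C^8$. A component of the preimage of $C_\varepsilon$ is a closed embedded minimal surface in this round $15$-sphere. Its universal cover is that of $C_\varepsilon$, so it is a complete stable plane.

For $n>15$, include this sphere totally geodesically in the $n$-sphere of the same radius. Each new normal direction contributes a separate summand
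$$\int\Big(|\nabla v|^2-\frac{v^2}{4m^2}\Big)$$
to the index form. On the universal cover this is nonnegative for large $m$, by (15) with $\alpha=0$. Rescaling to the unit sphere completes the proof. ∎

Theorems C and D leave open whether the round $S^n$ contains a complete stable immersed minimal plane when $5\le n\le14$.
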